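\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\F{{\mathbf F}}
\def\P{{\mathbf P}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\GL{\mathrm{GL}}
\def\GSp{\mathrm{GSp}}
\def\Sp{\mathrm{Sp}}
\def\Lag{\mathrm{Lag}}
\def\Lie{\mathrm{Lie}}
\def\Sym{\mathrm{Sym}}
\def\Fr{\mathrm{Fr}}
\def\ev{\mathrm{ev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\title[Families without special fibres]{Complete families of abelian varieties without special fibres}
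\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The specialization theorems of Serre, Noot \cite{Noot} and Andr\'e \cite{Andre} show that the moduli space $\cA_g$ of principally polarized abelian varieties has algebraic points lying on no proper special subvariety. If $g\ge 3$ then all proper special subvarieties have codimension at least $2$, and one may ask the same for curves. That is, one looks for curves $X\subset\cA_g$ with the following property:

(*): for every $x\in X(\C)$ the corresponding abelian variety has Mumford--Tate group $\GSp_{2g}$, and hence endomorphism ring $\Z$.

A very general complex curve satisfies (*), because there are only countably many special subvarieties. This argument says nothing about curves over $\Q$. For those, the Zilber--Pink conjecture predicts that a Hodge generic curve has finitely many points at which (*) fails (\cite{Pink}; \cite{Baldi}, Conj.~6.2). Cadoret and Tamagawa \cite{CT} proved that there are finitely many of any given degree. The difficulty is to treat all degrees at once.

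Here we prove that if $g\ge 41$ then (*) holds for {\sl almost all} complete intersection curves over $\Q$ of any fixed large degree in $\cA_g$ with level structure $n\ge 3$, the curves being ordered by the height of their equations. Thus for a set of curves of density one the finite set of the Zilber--Pink conjecture is empty. In addition, every algebraic point of such a curve has open Galois image, and so satisfies the Mumford--Tate conjecture. Both assertions come from a local theorem. Finitely many congruences on the equations of $X$, modulo a power of a single prime $p$, guarantee that at no point of $X(\bar\Q_p)$ does the local Galois group act through a proper reductive subgroup of $\GSp_{2g}$. These congruences hold with probability tending to $1$ as $p$ grows.

Unconditional cases of the Zilber--Pink conjecture in $\cA_g$ were obtained for curves with multiplicative degeneration by Daw and Orr \cite{DO} and Papas \cite{Papas}, and for subvarieties not defined over $\bar\Q$ in \cite{BD}, \cite{KT}, \cite{ADEF}. Curves in $\cA_2$ are treated in \cite{OpenAI}. None of these results applies to our curves, which are complete and defined over $\Q$. The bibliography of \cite{ADEF} also lists a preprint of OpenAI dated December 11, 2026, with the title {\sl Effective Zilber--Pink for mixed Shimura varieties}. We have not seen it and do not use it. The conjecture itself does not decide whether its finite set is ever empty, and it makes no assertion about Galois images, local or global.

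Several ideas in the proof are borrowed. Playing the $p$-adic period map against the centralizer of Frobenius is the method of Lawrence and Venkatesh \cite{LV}. Avoiding countably many subvarieties by a $p$-adically open condition goes back to Maulik and Poonen \cite{MP}, who did it for points. Coleman \cite{Coleman} bounded the ramification of torsion points on curves through the zeros of $p$-adic integrals; see \cite{DP} for an extension to unlikely intersections in abelian varieties. The growth estimate of \S\ref{ram} is in the style of Dwork \cite{Dwork}, and Frobenius classes are counted modulo $\ell$ as in \cite{Chavdarov}, \cite{Kowalski}.

The precise statements are given in \S\ref{mainr}, where the global theorem is reduced to the local one. Section \ref{groups} bounds the flag varieties of reductive subgroups of $\GSp_{2g}$, and \S\ref{periods} shows that the periods of all conjugates of an exceptional point lie on one such variety. In \S\ref{ram} we prove that a highly ramified exceptional point has many conjugates close to each other. By \S\ref{null}, almost no curve passes through such a configuration, and the same holds for points of large residue degree. Points of small degree are handled in \S\ref{count} by means of the stable cohomology of congruence subgroups. The proof is completed in \S\ref{end}.

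\section{Main results}
\label{mainr}

We fix integers $g\ge 41$ and $n\ge 3$ and put
$$N=g(g+1)/2,\qquad \Delta=\dim\Sp_{2g}=2g^2+g,\qquad m=\Delta+1.$$
Let $S$ be the moduli scheme over $\Z[1/n]$ of $g$-dimensional principally polarized abelian varieties $A$ with a symplectic isomorphism $A[n]\cong(\Z/n\Z)^g\times\mu_n^g$. It is smooth of relative dimension $N$ with geometrically connected fibres. We write $A_x$ for the abelian variety at a point $x$.

Fix a locally closed embedding $S_\Q\subset\P^\nu_\Q$ whose boundary has codimension at least $2$ in the closure. Any projective embedding of the Satake compactification will do. The embedding extends over $\Z[1/n_0]$ for some multiple $n_0$ of $2n$, which we allow ourselves to enlarge. Let $\bar S$ be the closure of $S$ in $\P^\nu$.

Fix an integer $D\ge\Delta$. Let $\cP$ be the affine space of $(N-1)$-tuples $f$ of forms of degree $D$ on $\P^\nu$, let $R$ be its dimension, and let $X_f\subset\bar S$ be the zero scheme of $f$. The tuples for which $X_f$ is contained in $S$ and is a smooth curve form an open subscheme $\cP^\circ$ of $\cP_{\Z[1/n_0]}$, non-empty by Bertini's theorem. Let $\cX\to\cP^\circ$ be the universal curve; it is smooth and projective. By the Lefschetz theorem (\cite{GM}, Part II, \S1.2) its fibres are geometrically connected, and $\pi_1(X_f(\C))\to\pi_1(S(\C))$ is surjective for $f\in\cP^\circ(\C)$.

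\begin{defn}
Let $A$ be a principally polarized abelian variety over a finite extension $K$ of $\Q_p$, and let $V=H^1_{\text{\'et}}(A_{\bar K},\Q_p)$. We call $A$ {\sl exceptional} if some open subgroup of $\Gal(\bar K/K)$ acts on $V$ through a connected reductive $\Q_p$-subgroup of $\GSp(V)$ other than $\GSp(V)$.
\end{defn}

\begin{rems}
\begin{enumerate}
\item[(i)] The property does not change under finite extensions of $K$. So we may speak of exceptional points of $S(\bar\Q_p)$.
\item[(ii)] A non-exceptional $A$ may well have reducible $V$. This is the case whenever it has good ordinary reduction.
\end{enumerate}
\end{rems}

\begin{lem}
\label{generic}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K$. Suppose that $A$ is not exceptional at some finite place of $K$. Then its Mumford--Tate group is $\GSp_{2g}$, and for every prime $\ell$ the image of $\Gal(\bar K/K)$ in $\GSp_{2g}(\Q_\ell)$ is open.
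\end{lem}

\begin{proof}
Let $G_\ell$ be the identity component of the Zariski closure of the $\ell$-adic image, and let $p$ be the residue characteristic of the given place. The group $G_p$ is reductive \cite{Faltings} and contains the image of an open subgroup of the decomposition group. Hence $G_p=\GSp_{2g}$. Since $G_p$ lies in the Mumford--Tate group \cite{DeligneH}, the latter is $\GSp_{2g}$ too. Equality with the Mumford--Tate group at one prime implies it at all primes (\cite{LP}, Th.~4.3), and the image is open in its Zariski closure \cite{Bogomolov}.
\end{proof}

\begin{thm}
\label{main}
Let $g\ge 41$, $n\ge 3$ and $D\ge 2g^2+g$. Among the tuples $f\in\cP(\Z)$ with coefficients in $[-B,B]$, a proportion tending to $1$ as $B\to\infty$ define a smooth complete curve $X_f\subset S_\Q$ with the following properties:
\begin{enumerate}
\item[(a)] For every $x\in X_f(\C)$ the Mumford--Tate group of $A_x$ is $\GSp_{2g}$. In particular $\End(A_x)=\Z$, and $X_f$ meets no proper special subvariety of $S$.
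\item[(b)] For every number field $K$, every $x\in X_f(K)$ and every prime $\ell$, the $\ell$-adic Galois image of $A_x$ is open in $\GSp_{2g}(\Q_\ell)$.
\end{enumerate}
\end{thm}

We give $\cP(\Z_p)=\Z_p^R$ its Haar probability measure.

\begin{thm}
\label{local}
Under the same assumptions there is $\varepsilon>0$ with the following property. For every large prime $p\equiv 1\pmod n$ there is an open set $U_p\subset\cP^\circ(\Z_p)$ of measure $1-O(p^{-\varepsilon})$ such that, for $f\in U_p$, no point of $X_f(\bar\Q_p)$ is exceptional.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} modulo Theorem \ref{local}]
Let $f\in\cP(\Z)\cap U_p$. Lemma \ref{generic} gives (b), and gives (a) for algebraic $x$. Special subvarieties are defined over $\bar\Q$, so if one of them meets $X_f$ then it does so at an algebraic point. This proves (a) in general.

The open set $U_p$ is an increasing union of finite unions of congruence classes. Hence the lower density of $\cP(\Z)\cap U_p$ is at least the measure of $U_p$. Now let $p\to\infty$.
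\end{proof}

The rest of the paper proves Theorem \ref{local}.

\section{Reductive groups of symplectic similitudes}
\label{groups}

In this section $V$ is a symplectic space of dimension $2g$ over an algebraically closed field of characteristic zero, $G=\GSp(V)$, and $\Lag(V)$ is the $N$-dimensional variety of Lagrangian subspaces. A {\sl Hodge cocharacter} is a cocharacter of $G$ whose weights on $V$ are $0$ and $1$. Its two weight spaces are Lagrangian.

For a connected reductive subgroup $H\subset G$, let $Y_H\subset\Lag(V)$ be the set of weight $1$ spaces of the Hodge cocharacters of $H$. It is a finite union of $H$-orbits, each of them a flag variety of $H$. If $H\subset H'$ then $Y_H\subset Y_{H'}$.

\begin{defn}
A subgroup of $G$ is {\sl standard} if it is one of the following:
\begin{enumerate}
\item[(I)] the stabilizer of a nondegenerate subspace $V_1$ of dimension $2j$, where $1\le j\le g/2$;
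\item[(II)] the subgroup preserving each of two complementary Lagrangians;
\item[(III)] a connected reductive subgroup $H\ne G$ that acts irreducibly on $V$ and has a Hodge cocharacter.
\end{enumerate}
\end{defn}

Standard subgroups contain the scalars. They fall into finitely many conjugacy classes, because there are finitely many faithful irreducible representations of semisimple Lie algebras in dimension $2g$.

\begin{lem}
\label{standard}
\begin{enumerate}
\item[(i)] A connected reductive subgroup $H\ne G$ having a Hodge cocharacter lies in a standard subgroup.
\item[(ii)] If $H$ is of type {\rm (I)} then $\dim Y_H=N-j(g-j)$. If $H$ is of type {\rm (II)} or {\rm (III)} then $\dim Y_H\le g^2/4$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that $H$ is reducible and preserves no proper non-zero nondegenerate subspace. Then every irreducible submodule is isotropic. Take one, $U$, and an $H$-stable complement $U'$ to $U^\perp$. Then $U'$ is irreducible and $U\oplus U'$ is nondegenerate. So $V=U\oplus U'$, and we are in type (II).

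(ii) In type (I) we have $Y_H=\Lag(V_1)\times\Lag(V_1^\perp)$. In type (II), $Y_H$ is the union of the Grassmannians of a $g$-dimensional space.

In type (III), $V$ is a tensor product of irreducible representations of the simple factors of $\Lie(H)$. A Hodge cocharacter has only two weights, so it is non-central on exactly one factor. Let $V'$ be the representation of that factor; it is self-dual. By the classification of such triples (\cite{DeligneS}, 1.3.9; \cite{Serre}, \S3) there are two possibilities.

In the first, $V'$ is an exterior power, a spin or a half-spin representation, and the flag variety is a projective space or a quadric. Its dimension is less than $\dim V'\le 2g\le g^2/4$.

In the second, $V'$ is the standard representation of $\mathfrak{sp}_{2k}$ or $\mathfrak{so}_{2k}$, and the flag variety consists of maximal isotropic subspaces. Here $V'\ne V$, since $V$ is symplectic and $H\ne G$. So $k\le g/2$, and the dimension is at most $k(k+1)/2\le g^2/4$.
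\end{proof}

\begin{cor}
\label{omega}
\begin{enumerate}
\item[(i)] There is $\delta\ge 1$, depending only on $g$, such that for every standard $H$ some non-zero section of the Pl\"ucker bundle $\cO(\delta)$ on $\Lag(V)$ vanishes on $Y_H$.
\item[(ii)] Let $\Omega\subset\Lag(V)^m$ be the Zariski closure of the union of the $Y_H^m$ over all standard $H$. Then $\Omega$ is $G$-stable and $\dim\Omega<m(N-1)$.
\end{enumerate}
\end{cor}

\begin{proof}
The $Y_H$ form finitely many orbits under $\Sp(V)$, and $\dim Y_H\le N-2$. This gives (i), and also $\dim\Omega\le m(N-2)+\Delta<m(N-1)$.
\end{proof}

\begin{lem}
\label{central}
Let $\pi\in G$ be a semisimple element whose centralizer in $\mathfrak{sp}(V)$ has dimension $\kappa<g^2/8$. Then there is a closed subset $Y(\pi)\subset\Lag(V)$ of dimension at most $N-2$ that contains $Y_H$ for every standard $H$ with $\pi\in H$.
\end{lem}

\begin{proof}
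The conjugates of a standard group $H_0$ that contain $\pi$ are parametrized by the fixed points of $\pi$ on $G/H_0$. At the point corresponding to $H$, the fixed locus has dimension at most
$$a=\dim\,(\Lie(G)/\Lie(H))^\pi.$$
It therefore suffices to check that $a+\dim Y_H\le N-2$.

The space $\Lie(G)/\Lie(H)$ is a quotient of $\mathfrak{sp}(V)$ and $\pi$ is semisimple, so $a\le\kappa$. In types (II) and (III) this gives $a+\dim Y_H<3g^2/8\le N-2$.

In type (I) we need $a\le j(g-j)-2$. Let $x_\alpha$ and $y_\alpha$ be the multiplicities of an eigenvalue $\alpha$ of $\pi$ on $V_1$ and $V_1^\perp$. Since $\Lie(G)/\Lie(H)=\Hom(V_1,V_1^\perp)$, we have $a=\sum x_\alpha y_\alpha$. The centralizer of $\pi$ is a product of general linear and symplectic algebras of eigenspaces, whence
$$\sum(x_\alpha+y_\alpha)^2\le 2\kappa<g^2/4.$$
Put $u=(\sum x_\alpha^2)^{1/2}$, so that $u\le 2j$. By the Cauchy--Schwarz inequality,
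$$a=\sum x_\alpha(x_\alpha+y_\alpha)-u^2<u(g/2-u).$$
If $j\le g/8$ then the right side is at most $jg-4j^2\le j(g-j)-3$. If $j>g/8$ then it is at most $g^2/16$, whereas $j(g-j)>7g^2/64\ge g^2/16+2$.
\end{proof}

\section{Periods of conjugate points}
\label{periods}

From now on $p\equiv 1\pmod n$ is a prime not dividing $n_0$. We write $O$ for the valuation ring of $\C_p$, with $|p|=p^{-1}$, and put $W=W(\bar\F_p)$ and $L=W[1/p]\subset\C_p$. The distance $d$ on $\P^\nu(O)$ is defined by the rule that $d(x,x')\le|a|$ if and only if $x\equiv x'\pmod a$. An element of $\Gal(\bar\Q_p/\Q_p)$ has {\sl degree} $j\ge 0$ if it acts on $\bar\F_p$ as the $p^j$th power. The elements of degree $0$ form the inertia group $I$.

For $z\in S(\bar\F_p)$ put $V_z=H^1_{\mathrm{cris}}(A_z/W)\otimes L$. Let $\cH$ be the first de Rham cohomology of the universal abelian scheme. On the residue polydisc of $z$, the Gauss--Manin connection identifies $\cH$ with the constant bundle $V_z$ \cite{BO}. The Hodge filtration then defines the {\sl period map}
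$$x\mapsto F(x)\in\Lag(V_z)$$
on that polydisc. It is rigid analytic over $L$. It is \'etale, because the Kodaira--Spencer map of $S$ is an isomorphism.

Let $\Fr$ be the Frobenius map of $S_{\F_p}$. The relative Frobenius isogenies give linear similitudes
$$\varphi^j:V_{\Fr^jz}\to V_z.$$
If $z$ has degree $k$ over $\F_p$, we put $\pi_z=\varphi^k\in\GSp(V_z)$. It is induced by the Frobenius endomorphism of $A_z$ over $\F_{p^k}$, and so is semisimple.

\begin{lem}
\label{conj}
Let $x\in S(\bar\Z_p)$ be an exceptional point with reduction $z$. Then there is a standard subgroup $H\subset\GSp(V_z\otimes\C_p)$ such that:
\begin{enumerate}
\item[(i)] $\varphi^jF(\sigma x)\in Y_H$ for every $j\ge 0$ and every $\sigma$ of degree $j$;
\item[(ii)] $\pi_z\in H$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a finite extension $K$ of $\Q_p$ over which $x$ is defined and whose Galois group acts through a proper connected reductive subgroup of $\GSp$. This subgroup is the pointwise stabilizer of a finite family of tensors (\cite{DeligneH}, Prop.~3.1). The crystalline comparison isomorphism turns them into tensors $t_\alpha$ of $V_z$, defined over the maximal unramified subfield of $K$ and fixed by the semilinear Frobenius. Their stabilizer $H_z$ is a form of the original subgroup, hence a proper connected reductive subgroup of $\GSp(V_z)$. The Hodge filtration is split by a cocharacter of $H_z$ (\cite{Kisin}, Lemma 1.4.5). Thus $F(x)\in Y_{H_z}$. Let $H$ be a standard subgroup containing $H_z$.

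An element $\sigma$ of degree $j$ induces a semilinear bijection $V_z\to V_{\Fr^jz}$ taking $F(x)$ to $F(\sigma x)$. So $F(\sigma x)$ is split by a cocharacter fixing the tensors $\sigma t_\alpha$. The composite $\varphi^j\circ\sigma$ is the $j$th power of the semilinear Frobenius, whence $\varphi^j(\sigma t_\alpha)=t_\alpha$. This proves (i).

Taking $\sigma\in\Gal(\bar K/K)$ of positive degree, we see that a positive power of $\pi_z$ lies in $H_z$. Since $p\equiv 1\pmod n$, the Frobenius endomorphism is the identity on $A_z[n]$. Its eigenvalues are therefore algebraic integers congruent to $1$ modulo $n$. As $n\ge 3$, the multiplicative group they generate is torsion-free. Hence $\pi_z$ and each of its positive powers generate Zariski dense subgroups of the same torus. This proves (ii).
\end{proof}

\section{Ramified points}
\label{ram}

In characteristic $p$, the tangent space of $S$ at $z$ is $\Sym^2H^1(A_z,\cO)$. Frobenius induces a $p$-linear operator $\Theta$ on it. For a tangent vector $v$ put
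$$h(z,v)=\Theta v\wedge\Theta^2v\wedge\dots\wedge\Theta^Nv.$$
This is a section of a line bundle on the variety of tangent lines of $S_{\F_p}$. If $h(z,v)\ne 0$ then $\Theta$ is bijective, so $A_z$ is ordinary. At an ordinary point $\Theta$ has a fixed basis, and $h$ is the Moore determinant $\det(b_i^{p^k})_{1\le i,k\le N}$ of the coordinates $b_i$ of $v$. In particular $h$ is not identically zero. We pull $h$ back to $\cX_{\F_p}$ by means of the tangent lines to the fibres.

\begin{defn}
A tuple $\bar f\in\cP^\circ(\F_p)$ is {\sl nondegenerate} if $h$ does not vanish identically on $X_{\bar f}$.
\end{defn}

\begin{thm}
\label{close}
There are $e_0$ and $\rho_0<1$, depending on $p$, with the following property. Let $f\in\cP^\circ(\Z_p)$ have nondegenerate reduction, and let $x\in X_f(\bar\Q_p)$ be an exceptional point such that $\Q_p(x)$ has ramification index $e>e_0$. Then $x$ has $I$-conjugates $x_1,\dots,x_m$ with
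$$|p|<d(x_i,x_j)\le\rho_0\qquad(i\ne j).$$
\end{thm}

The conjugates of $x$ are zeros of one analytic function on a residue disc. We will show that this function has $O(e)$ zeros in the relevant region, while each conjugate lies in a large cluster of zeros. The clusters must then overlap.

Let $\cE$ be the direct image on $S$ of the bundle $\cO(\delta)$ on the Lagrangian Grassmannian of $\cH$. After enlarging $n_0$ it is a locally free quotient of $\Sym^\delta(\Lambda^g\cH^\vee)$, of rank $r$ say, and it inherits the Gauss--Manin connection $\nabla$. Evaluation at the Hodge subspace is a surjection $\ev:\cE\to\omega^{-\delta}$, where $\omega$ is the determinant of the Hodge bundle.

Cover $\cX$ by finitely many affine {\sl charts}. On each of them choose a function $t$ that is an \'etale coordinate along the fibres, and trivializations of $\cE$ and $\omega$. On a chart, $\ev$ is a section of $\cE^\vee$.

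\begin{lem}
\label{jets}
There is an integer $M$ such that, after enlarging $n_0$, the sections $\nabla_{\partial/\partial t}^k\,\ev$ with $0\le k<M$ generate $\cE^\vee$ on every chart.
\end{lem}

\begin{proof}
The loci where these sections fail to generate are closed and decrease with $M$. Suppose that a complex point $(f,x)$ lies in all of them. Then $\ev$ kills a non-zero germ of a horizontal section of $\cE$ on $X_f(\C)$ at $x$. By analytic continuation, the germs killed by $\ev$ form a subspace stable under monodromy. The monodromy group is Zariski dense in $\Sp_{2g}$, which acts irreducibly on $H^0(\Lag,\cO(\delta))$. So $\ev$ kills all horizontal germs, contrary to its surjectivity.

Hence one of the loci is empty in characteristic zero, and it lies over finitely many primes.
\end{proof}

We also make $n_0$ divisible by $M!$. Let $C'$ be a complete algebraically closed extension of $\Q_p$ with valuation ring $O'$, and let $(f,x)$ be an $O'$-point of a chart. Then $s=t-t(x)$ is a parameter on the residue disc of $x$ in $X_f$, and it identifies $d$ with the usual distance. For $w\in\cE_x\otimes C'$ let $\lambda$ be the horizontal section on this disc with value $w$ at $x$, and put
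$$y=\ev(\lambda)=\sum_{k\ge 0}a_ks^k.$$
Here $k!\,a_k=(\nabla^k\ev)(w)$ is a regular function of $(f,x,w)$, linear in $w$. With the maximum norm on $\cE$, Lemma \ref{jets} gives
\begin{equation}
\label{coef}
|a_k|\le\|w\|/|k!|,\qquad\max_{k<M}|a_k|=\|w\|.
\end{equation}
Write $|\cdot|_\rho$ and $\|\cdot\|_\rho$ for the Gauss norms of radius $\rho<1$. Applying \eqref{coef} at every point of the disc $|s|\le\rho$, together with Cauchy's inequalities, we get
\begin{equation}
\label{compare}
\rho^M\|\lambda\|_\rho\le|y|_\rho\le\|\lambda\|_\rho.
\end{equation}

\begin{rem}
\label{smalldisc}
If $w\ne 0$ then $y$ has at most $2M$ zeros in the disc $|s|\le|p|$. Indeed, by \eqref{coef} we have $|a_kp^k|\le p^{-k/2}\|w\|$ for all $k$, and $|a_kp^k|>p^{-M}\|w\|$ for some $k$.
\end{rem}

\begin{lem}
\label{upper}
There is an integer $c_1$ with the following property. Let $f\in\cP^\circ(\Z_p)$, $x\in X_f(W)$ and $0\ne w\in\cE_x\otimes L$. Then for $0<v\le 1$ the function $y$ has at most $c_1/v$ zeros in the disc $|s|\le p^{-v}$.
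\end{lem}

\begin{proof}
Put $c=\delta g$. Use the Frobenius lift $s\mapsto s^p$ on $W[[s]]$. The Frobenius of $\cH$ and $p$ times its inverse are integral. So the semilinear Frobenius $\Phi$ acts on horizontal sections of $\cE$ by
$$(\Phi\lambda)(s)=A(s)\,\lambda^\sigma(s^p),$$
where $\sigma$ is the Frobenius of $L$ and the matrices $A$ and $A^{-1}$ have entries in $p^{-c}W[[s]]$. Consequently, for $i\ge 1$,
$$\|\Phi^i\lambda\|_\rho\le p^{ci}\|\lambda\|_{\rho^{p^i}}\le p^{ci}\|\lambda\|_{\rho^p}.$$

The operator $\Psi=p^c\Phi^{-1}$ preserves the lattice $\cE_x$. Put $\lambda'=\Phi^r\lambda$. The vectors $\Psi^i\lambda'$ with $i\ge 0$ span a finitely generated $W$-module of rank at most $r$. Its reduction modulo $p$ is spanned by the first $r$ of them, and by Nakayama's lemma so is the module itself. Expressing $\Psi^r\lambda'=p^{cr}\lambda$ in this way, we obtain
$$\lambda=\sum_{i=1}^r b_i\Phi^i\lambda,\qquad b_i\in p^{-ci}W.$$
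Hence $\|\lambda\|_\rho\le p^{2cr}\|\lambda\|_{\rho^p}$ for all $\rho<1$.

Now take $\rho=p^{-v}$, and let $Z$ be the number of zeros of $y$ in $|s|\le\rho$. By \eqref{compare},
$$p^{Zv(1-1/p)}|y|_\rho\le|y|_{\rho^{1/p}}\le p^{2cr}\|\lambda\|_\rho\le p^{2cr+M}|y|_\rho.$$
So we may take $c_1=2(2cr+M)$.
\end{proof}

\begin{lem}
\label{unbounded}
Let $(f,x)$ be an $O'$-point of a chart at whose reduction $h\ne 0$. If $w\ne 0$ and $a_0=0$, then the coefficients $a_k$ are unbounded.
\end{lem}

\begin{proof}
Let $k'$ be the residue field of $O'$, and choose an embedding $W(k')\subset O'$ inducing the identity on $k'$. The reduction $z$ of $x$ is ordinary. By Serre--Tate theory (\cite{Katz}, \S\S3--4), the completion of $S_{W(k')}$ at $z$ is a formal torus with $N$ coordinates $q_{ij}=q_{ji}$. Over it, $\cH$ has a symplectic basis $e_1,\dots,e_g,\eta_1,\dots,\eta_g$ in which the $e_i$ are horizontal and fixed by Frobenius, the $\eta_i$ span the Hodge bundle, and
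$$\nabla\eta_i=\sum_je_j\,d\log q_{ij}.$$
On our disc the $q_{ij}$ become units of $O'[[s]]$. Let $\tau(s)$ be the symmetric matrix $(\log q_{ij}(s))$. Then the frame $\eta-\tau e$ is horizontal.

{\bf Step 1}. Evaluate $\lambda$ on the Lagrangian frame $\eta-\tau e+ue$, where $u$ is a variable symmetric matrix. The result is a non-zero polynomial $P(u)$ with coefficients in $C'$. Up to a unit of $O'[[s]]$ we have $y=P(\tau(s))$. Since $a_0=0$, the polynomial $P$ is not constant.

Suppose that the $a_k$ are bounded. By \eqref{compare}, $\|\lambda\|_\rho$ stays bounded as $\rho\to 1$. Evaluating $\lambda$ on the integral frame $\eta+ue$ gives $P(\tau(s)+u)$. So all partial derivatives of $P$, of all orders, are bounded along $\tau(s)$. One of them has degree exactly one. Hence there are $c_{ij}\in O'$, not all in the maximal ideal, such that the series
$$\sum_{i\le j}c_{ij}\log q_{ij}(s)$$
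has bounded coefficients.

{\bf Step 2}. Write $q_{ij}'/q_{ij}=\sum_k\beta_{ij,k}s^k$, and let $b_{ij}\in k'$ be the reduction of $\beta_{ij,0}$. The coefficient of $s^{p^k}$ in the series above is $p^{-k}\sum c_{ij}\beta_{ij,p^k-1}$. Logarithmic differentials are fixed by the Cartier operator, so $\beta_{ij,p^k-1}$ reduces to $b_{ij}^{p^k}$. Therefore
$$\sum_{i\le j}\bar c_{ij}\,b_{ij}^{p^k}=0\quad\text{for all large }k.$$
By the formula for $\nabla\eta_i$, the $b_{ij}$ are the coordinates of the tangent vector $\partial/\partial s$ at $z$ in a basis fixed by $\Theta$. Their Moore determinant is non-zero, because $h\ne 0$. So the equations for $N$ consecutive values of $k$ force all $\bar c_{ij}$ to vanish. This is a contradiction.
\end{proof}

Refine the charts over $\Z_p$ so that the line bundle of which $h$ is a section is trivial on each of them. On each chart lift $h$ to a regular function $\tilde h$.

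\begin{lem}
\label{cluster}
For every positive integer $K$ there is $\rho_0<1$ with the following property. If $(f,x)$ is an $O$-point of a chart with $|\tilde h(f,x)|\ge\rho_0$, and if $w\ne 0$ and $a_0=0$, then $y$ has at least $K$ zeros in the disc $|s|\le\rho_0$, counted with multiplicity.
\end{lem}

\begin{proof}
Suppose not. Then there are numbers $\rho_i\to 1$, a chart $\cU$, and points $\xi_i=(f_i,x_i,w_i)$ of $(\cU\times{\mathbf A}^r)(O)$ with $\|w_i\|=1$ that violate the assertion for $\rho_i$. As there are fewer than $K$ zeros, the Gauss norm of radius $\rho_i$ is attained at an index less than $K$. So by \eqref{coef},
$$|a_k(\xi_i)|\,\rho_i^k\le 1/|K!|\quad\text{for all }k.$$

Take the limit of the seminorms $\psi\mapsto|\psi(\xi_i)|$ along a non-principal ultrafilter. It is a multiplicative seminorm on the coordinate ring of $\cU\times{\mathbf A}^r$, bounded by $1$ and extending the absolute value of $\Z_p$. It therefore comes from an $O'$-point $\xi$, for some $C'$. At $\xi$ we have $|\tilde h|=1$, $\|w\|=1$, $a_0=0$ and $|a_k|\le 1/|K!|$ for all $k$. This contradicts Lemma \ref{unbounded}.
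\end{proof}

\begin{proof}[Proof of Theorem \ref{close}]
Let $\rho_0$ be given by Lemma \ref{cluster} for $K=2Mmc_1$. Let $z$ be the reduction of $x$, and centre the parameter $s$ at a $W$-point of $X_f$ above $z$. The point $x$ has exactly $e$ conjugates under $I$. They all satisfy $|s|=p^{-v}$ for the same $v$, and $v\ge 1/e$.

By Lemma \ref{conj} and Corollary \ref{omega}(i), a non-zero section of $\cO(\delta)$ vanishes at the periods of all these conjugates. The set of these periods is stable under $\Gal(\bar L/L)$, so the section may be chosen over $L$. It is a horizontal section $\lambda$ of $\cE$, and $y=\ev(\lambda)$ vanishes at the $e$ conjugates. Lemma \ref{upper} gives $e\le c_1/\min(v,1)$. So for $e>c_1$ we have $v\le c_1/e$.

The reduction $\bar f$ is nondegenerate, and there are only finitely many tuples over $\F_p$. Hence the order of vanishing of $h$ on $X_{\bar f}$ at $z$ is at most a number $c_2$ independent of $f$ and $z$. On the disc, $\tilde h$ is an element of $W[[s]]$. So for $e>c_1c_2$ we have $|\tilde h|\ge p^{-c_1c_2/e}$ at every conjugate of $x$. Choose $e_0\ge c_1(c_2+1)$ so large that both $p^{-c_1c_2/e_0}$ and $p^{-1/e_0}$ exceed $\rho_0$.

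Consider the closed discs of radius $\rho_0$ about the conjugates. Any two are equal or disjoint, and each contains at least $K$ zeros of $y$ by Lemma \ref{cluster}. They all lie in $|s|\le p^{-1/e}$, where $y$ has at most $c_1e$ zeros. So there are at most $c_1e/K=e/(2Mm)$ distinct discs, and one of them contains at least $2Mm$ conjugates. By Remark \ref{smalldisc}, these conjugates occupy at least $m$ distinct closed discs of radius $|p|$. Choose one conjugate from each of $m$ such discs.
\end{proof}

\section{Negligible sets of curves}
\label{null}

We call a subset of $\cP(\Z_p)$ {\sl negligible} if it is closed and has measure zero. Let $S^{\mathrm{rig}}$ be the generic fibre of the $p$-adic completion of $S_O$. It is a quasi-compact rigid space whose set of points is $S(O)$. Here and in \S\ref{count} we use the fact that a finite subscheme of $\P^\nu$ of length at most $D+1$ imposes independent conditions on forms of degree $D$.

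\begin{lem}
\label{thin}
Let $1\le u\le m$. Let $\cZ$ be a closed analytic subset of a quasi-compact open subspace of $(S^{\mathrm{rig}})^u$. Suppose that $\cZ$ consists of tuples of distinct points and that $\dim\cZ<u(N-1)$. Then the $f\in\cP(\Z_p)$ that vanish at all $u$ points of some tuple in $\cZ$ form a negligible set.
\end{lem}

\begin{proof}
Let $\cW$ be the space of pairs $(f,(x_i))$, where $f$ lies in the closed unit polydisc of dimension $R$, $(x_i)\in\cZ$, and $f(x_i)=0$ for all $i$. It is quasi-compact. Its fibres over $\cZ$ have dimension $R-u(N-1)$, so $\dim\cW<R$. We have to show that the image of $\cW$ meets $\Z_p^R$ in a negligible set, and we may assume that $\cW$ is affinoid.

If $f_0$ is not in the image, then the coordinates of $f-f_0$ generate the unit ideal on $\cW$. So $\|f-f_0\|$ is bounded below on $\cW$. Thus the image is closed.

As the characteristic is zero, $\cW$ is a finite union of smooth locally closed subspaces on each of which the projection has constant rank, necessarily less than $R$. By the constant rank theorem, every point of such a stratum has a neighbourhood in it whose image lies in the zero set of a non-zero convergent power series on a small polydisc. Countably many of these neighbourhoods suffice, because $\C_p$ is a separable metric space. Each of the zero sets meets $\Z_p^R$ in a set of measure zero, by the theorems of Strassmann and Fubini.
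\end{proof}

\begin{defn}
A point $z\in S(\bar\F_p)$ is {\sl bad} if the centralizer of $\pi_z$ in $\mathfrak{sp}(V_z)$ has dimension at least $g^2/8$.
\end{defn}

For $x\in\P^\nu(O)$, let $x^{(j)}$ be the point obtained by raising its homogeneous coordinates to the power $p^j$. For each $z\in S(\bar\F_p)$ fix a lift $\tilde z\in S(W)$.

\begin{thm}
\label{negl}
Let $\rho\in p^\Q$ satisfy $|p|\le\rho<1$. Outside a negligible set of tuples $f$, the set $X_f(O)\cap S(O)$ contains neither of the following:
\begin{enumerate}
\item[(i)] points $x_1,\dots,x_m$, at mutual distances at least $|p|$, such that
$$d(x_i,x_1^{(j_i)})\le\rho\ \text{ for all }i,\qquad\bigl(\varphi^{j_i}F(x_i)\bigr)_{1\le i\le m}\in\Omega,$$
where $(j_1,\dots,j_m)$ is $(0,0,\dots,0)$ or $(0,1,\dots,m-1)$;
\item[(ii)] a point $x$ whose reduction $z$ has degree less than $m$ and is not bad, such that $d(x,\tilde z)\le\rho$ and $F(x)\in Y(\pi_z)$.
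\end{enumerate}
\end{thm}

\begin{proof}
(i) The conditions on distances are non-strict inequalities. They define a quasi-compact open subspace $\cT\subset(S^{\mathrm{rig}})^m$. Locally on the formal completion of $S$, choose a lift $\phi$ of Frobenius. On $\cT$ the points $x_i$ and $\phi^{j_i}(x_1)$ are at distance at most $\rho$. Since $\cH$ is a convergent $F$-isocrystal \cite{Ogus}, its Taylor isomorphism followed by its Frobenius structure gives analytic similitudes $\mathrm{pr}_i^*\cH\to\mathrm{pr}_1^*\cH$ over $\cT$. On each product of residue polydiscs they are the maps $\varphi^{j_i}$.

Hence the condition involving $\Omega$ defines a closed analytic subset $\cZ\subset\cT$. Near any of its points, $\cZ$ is the preimage of $\Omega$ under an \'etale map. So $\dim\cZ<m(N-1)$ by Corollary \ref{omega}(ii), and Lemma \ref{thin} applies.

(ii) There are finitely many such $z$. For each of them, the points $x$ in question form a closed analytic subset of a closed polydisc, of dimension at most $N-2$ by Lemma \ref{central}. Apply Lemma \ref{thin} with $u=1$.
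\end{proof}

\section{Counting over finite fields}
\label{count}

In this section $p$ varies, and implied constants depend only on $g$, $n$, $D$ and the embedding of $S$. We use the smooth projective toroidal compactifications of \cite{FC}, Ch.~IV, Th.~6.7 and Ch.~V, Th.~5.8. They exist at every level $n'\ge 3$ over $\Z[\zeta_{n'},1/n']$, have a relative normal crossings boundary, and carry a semi-abelian scheme extending the universal abelian scheme.

\begin{lem}
\label{nondeg}
All but a proportion $O(1/p)$ of the tuples $\bar f\in\cP(\F_p)$ lie in $\cP^\circ(\F_p)$ and are nondegenerate.
\end{lem}

\begin{proof}
The complement of $\cP^\circ(\F_p)$ has proportion $O(1/p)$.

The polarization identifies $H^1(A_z,\cO)$ with $\Lie(A_z)$, and Frobenius with the $p$th power operation. So $\Theta$ extends to $\Sym^2\Lie$ on the toroidal compactification. The bundle of lines in $\Sym^2\Lie$ is a fixed projective scheme of relative dimension $2N-1$. On its fibre modulo $p$, the section $h$ extends to a non-zero section of $\det(\Sym^2\Lie)\otimes\cO(p+p^2+\dots+p^N)$. Its divisor therefore has degree $O(p^N)$. Put $Q=p^{N+1}$. It follows that $h$ vanishes at $O(p^NQ^{2N-2})$ pairs $(z,v)$ consisting of a point of $S$ and a tangent line, both defined over $\F_Q$.

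Keep only the pairs in which $z$ has degree exactly $N+1$. Such a pair defines a subscheme of $\P^\nu_{\F_p}$ of length $2N+2\le D+1$. A random tuple $\bar f$ vanishes on this subscheme with probability $Q^{-2(N-1)}$. So the average number of these pairs on which $\bar f$ vanishes is $O(p^N)$.

If $\bar f\in\cP^\circ(\F_p)$ is degenerate, this number is $Q+O(Q^{1/2})$ by Weil's bound for the curve $X_{\bar f}$. Hence the degenerate tuples have proportion $O(p^N/Q)=O(1/p)$.
\end{proof}

\begin{thm}
\label{badcount}
Let $q=p^k$. The number of bad points of degree $k$ is $O(q^{N-\theta})$, where
$$\theta=\frac{g(g-8)}{32g+16}.$$
\end{thm}

\begin{proof}
We may assume that $q$ is large. Choose a prime $\ell\nmid 2np$ between $\frac14q^{g/(2\Delta)}$ and $q^{g/(2\Delta)}$, and put $\Gamma=\Sp_{2g}(\F_\ell)$. Then
$$\ell^\Delta/2\le\#\Gamma\le\ell^\Delta\le q^{g/2}.$$
Let $\Gamma_q\subset\GSp_{2g}(\F_\ell)$ be the coset of elements with multiplier $q$. Let $\Sigma\subset\Gamma_q$ consist of the elements whose centralizer in $\mathfrak{sp}_{2g}(\F_\ell)$ has dimension at least $g^2/8$.

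{\bf Step 1}. The dimension of the centralizer of a semisimple similitude is determined by its multiplier and characteristic polynomial. So for the Frobenius endomorphism it is the same in crystalline and in $\ell$-adic cohomology, and it can only grow under reduction modulo $\ell$. Thus at a bad point $z$ of degree $k$, Frobenius acts on $A_z[\ell]$ by an element of $\Sigma$ in every symplectic basis.

In characteristic zero, the characteristic polynomials of elements of $\Sp_{2g}$ depend on $g$ parameters, and each belongs to finitely many conjugacy classes. So the locus where the centralizer has dimension at least $g^2/8$ has dimension at most $\Delta+g-g^2/8$. The same then holds in all large characteristics. Over $\bar\F_\ell$, the variety defining $\Sigma$ is a scalar multiple of this locus, and its equations have bounded degree. Hence
$$\#\Sigma/\#\Gamma=O(\ell^{\,g-g^2/8})=O(q^{-\theta}).$$

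{\bf Step 2}. For $\gamma\in\Gamma_q$, consider the \'etale group scheme $\F_\ell^{2g}$ over $\F_q$ on which Frobenius acts by $\gamma$. Let $S_\gamma\to S_{\F_q}$ classify symplectic isomorphisms between this group scheme and $A[\ell]$. Geometrically, $S_\gamma$ is the connected moduli space of level $n\ell$. Since that space has a good compactification, its Betti numbers $b_i$ are those of the principal congruence subgroup $\Gamma(n\ell)\subset\Sp_{2g}(\Z)$.

This subgroup has index $\#\Gamma$ in $\Gamma(n)$, which has a finite classifying space. So $b_i=O(\#\Gamma)$ for all $i$. On the other hand, in degrees $i\le g-1$ the real cohomology of every subgroup of finite index in $\Sp_{2g}(\Z)$ is the stable cohomology. This is Borel's theorem \cite{Borel}, in the range given by \cite{Tshishiku}, Th.~2. So $b_i=O(1)$ for $i\le g-1$. The trace formula, Poincar\'e duality and Deligne's bound on weights \cite{DeligneW} now give
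$$\#S_\gamma(\F_q)\le\sum_ib_iq^{N-i/2}=O\bigl(q^N+\#\Gamma\cdot q^{N-g/2}\bigr)=O(q^N).$$

{\bf Step 3}. A bad point of degree $k$, together with any of the $\#\Gamma$ symplectic bases of its $\ell$-torsion, gives a point of $S_\gamma(\F_q)$ for some $\gamma\in\Sigma$. So the number of bad points is at most
$$\frac1{\#\Gamma}\sum_{\gamma\in\Sigma}\#S_\gamma(\F_q)=O(q^{N-\theta}).\qedhere$$
\end{proof}

The exponent $\theta$ increases with $g$ and equals $1353/1328$ for $g=41$. Thus $\theta>1$.

\begin{cor}
\label{nobad}
The proportion of $\bar f\in\cP(\F_p)$ for which $X_{\bar f}$ contains a bad point of degree less than $m$ is $O(p^{1-\theta})$.
\end{cor}

\begin{proof}
A random tuple vanishes at a given point of degree $k<m$ with probability $p^{-k(N-1)}$. By Theorem \ref{badcount}, the proportion is $\sum_{k<m}O(p^{k(1-\theta)})$.
\end{proof}

\section{Proof of Theorem \ref{local}}
\label{end}

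Let $e_0$ and $\rho_0$ be as in Theorem \ref{close}. Choose $\rho\in p^\Q$ with
$$\max(\rho_0,\,p^{-1/e_0})\le\rho<1.$$
Let $U_p$ be the set of $f\in\cP^\circ(\Z_p)$ that satisfy three conditions: the reduction $\bar f$ is nondegenerate; $X_{\bar f}$ has no bad point of degree less than $m$; and $f$ lies outside the negligible set of Theorem \ref{negl}. This set is open. By Lemma \ref{nondeg} and Corollary \ref{nobad}, its measure is $1-O(p^{-\varepsilon})$ with $\varepsilon=\min(1,\theta-1)$.

Let $f\in U_p$, and suppose that $x\in X_f(\bar\Q_p)$ is exceptional. Since $X_f$ is proper over $\Z_p$, we have $x\in S(\bar\Z_p)$. Let $z$ be the reduction of $x$, let $e$ be the ramification index of $\Q_p(x)$, and let $H$ be the standard subgroup of Lemma \ref{conj}.

Assume that $e>e_0$. Take the conjugates $x_1,\dots,x_m$ given by Theorem \ref{close}. Their periods all lie in $Y_H$. So they form a configuration as in Theorem \ref{negl}(i), with all $j_i=0$. This is excluded.

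Assume that $e\le e_0$ and that $z$ has degree at least $m$. Choose $\sigma$ of degree $1$ and put $x_i=\sigma^{i-1}x$ for $1\le i\le m$. These points have distinct reductions, so their mutual distances are $1$. The affine coordinates of $x$ are within $p^{-1/e}$ of the Teichm\"uller lifts of the coordinates of $z$. Hence $d(x_i,x_1^{(i-1)})\le p^{-1/e}\le\rho$. By Lemma \ref{conj}(i), all $\varphi^{i-1}F(x_i)$ lie in $Y_H$. This is a configuration as in Theorem \ref{negl}(i), with $j_i=i-1$, and it is excluded too.

Assume finally that $e\le e_0$ and that $z$ has degree less than $m$. Then $z$ is not bad, and $d(x,\tilde z)\le p^{-1/e}\le\rho$. By Lemma \ref{conj} we have $\pi_z\in H$ and $F(x)\in Y_H$. So $F(x)\in Y(\pi_z)$ by Lemma \ref{central}, which Theorem \ref{negl}(ii) excludes.

Thus $X_f$ has no exceptional point. This proves Theorem \ref{local}, and with it Theorem \ref{main}. \qed

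\begin{rem}
The hypothesis $g\ge 41$ serves to make $\theta>1$; the other arguments need only $g\ge 8$. One expects Theorem \ref{main} to hold for all $g\ge 3$, but we do not prove it for $3\le g\le 40$. For $g=2$ it is false, since the Hodge locus of a Hodge generic subvariety of $\cA_g$ of dimension at least $g-1$ is dense \cite{KU}.
\end{rem}

\end{document}
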